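# Covariate-Adjusted Projections and Near-Maximal Space Lower Bounds for Data Structures over the Reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** A static data structure stores $n$ numbers in $s$ cells and answers each of $m$ queries by reading $t$ cells. For explicit problems with polynomially many queries, the known lower bounds on $s$ decay to $n^{1+O(1/t)}$, even when the cells hold linear forms. It has been open whether some such problem needs $n^{1+\Omega(1)}$ cells for every constant $t$. We settle this question over the reals, and hence in the group model, with the optimal exponent. If the queries are nearly orthogonal, then $t\le\frac12\sqrt{\log\log m}$ probes require $s\ge m^{1-o(1)}$ cells. Coefficients are unrestricted, probes may be adaptive, and preprocessing may be nonlinear. The proof reads a data structure as a regression design and adjusts each probe for the others, which controls cancellation without a condition number. As an application, halfspace range summation in $\mathbb R^d$ with constantly many probes needs $n^{d-o(1)}$ cells, matching a table of all answers.

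## 1 Introduction

Many tasks in geometry and databases ask us to preprocess $n$ weights so that prescribed sums of them can be retrieved quickly. In halfspace range summation, for example, the weights sit on $n$ points of $\mathbb R^d$, and a query asks for the total weight in a halfspace. A table of $O(n^d)$ cells answers every query with one probe. When subtraction is forbidden, Chazelle (1989) proved that about $n^d$ cells are necessary for fast simplex queries. Extending such bounds to the group model, which allows subtraction, is a long-standing problem (Agarwal and Erickson, 1999).

The difficulty is not specific to geometry. Most static lower bounds come from cell sampling (Siegel, 2004; Panigrahy et al., 2010; Larsen, 2012), which gives roughly $s\ge n(m/n)^{1/t}$. Korten et al. (2025) raised the exponent to about $2/t$ for cells with few bits. These exponents vanish as $t$ grows. To our knowledge, no explicit family of $m=n^{O(1)}$ subset sums was known to need a superconstant number of probes at space $n^{1.01}$, even for linear data structures. Dvir et al. (2019) and Viola (2019) discuss this barrier.

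Nearly orthogonal queries are natural candidates. A stored vector can be strongly correlated with only a few of them, so one expects to need about $m$ stored vectors. Three things obstruct this argument. First, a query can be a tiny difference of huge stored vectors, correlated with none of them. Second, the residuals left by such cancellations can cancel again. Third, the coefficients can occupy arbitrarily many scales.

In this article we overcome these obstacles and prove

$$
t\le\tfrac12\sqrt{\log\log m}\quad\Longrightarrow\quad s\ge m^{1-o(1)}.
$$

Our argument resembles an idea of Pan, Mai and Zhang (2018) in tensor classification, and we borrow their terminology. They show that a covariate with no marginal effect can matter greatly, because it cancels variation in other predictors. They therefore measure each predictor after regressing out the covariates, and separate direct from indirect effects. We treat the $t$ probes as $t$ groups of predictors and perform a similar adjustment for every subset of the groups. The orthogonality of adjusted predictors then bounds each indirect effect by products of effects of lower order, however severe the cancellation is.

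Earlier bounds in the group model concern other regimes. Pătraşcu (2007) proved a nearly logarithmic query bound at nearly linear space, and Golovnev et al. (2020) a polynomial query bound at linear space. The spectral and discrepancy methods of Chazelle (1998) and Larsen (2014) address offline and dynamic problems. Field-theoretic arguments handle matrices with entries such as square roots of distinct primes (Lokam, 2009), but not $0/1$ matrices.

Several of our tools have precedents. The adjustment is that of Frisch and Waugh (1933). Our effects are analogues of the components of Hoeffding (1948), and the identity relating them resembles the Weinberg–van Winter equation (Reed and Simon, 1978). Our selection of queries is related to the decomposition of Arora et al. (2010). Reweighting to control leverage appears in Forster (2002), Barak et al. (2011) and, closest to our use, Cohen et al. (2015). We prove the versions that we need.

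Section 2 introduces the model and the effects. Section 3 selects a subset of the queries and thresholds the effects, and Section 4 reweights the queries. Section 5 states the lower bounds, Section 6 applies them, and Section 7 discusses their limits. All proofs are in the Supplementary Materials at the end.

### 1.1 Review of some matrix notation

Let $[t]=\{1,\dots,t\}$. Logarithms are natural unless marked. We write $\|A\|$ and $\|A\|_F$ for the operator and Frobenius norms, and $\sigma_1(A)\ge\sigma_2(A)\ge\cdots$ for the singular values. Functions of symmetric matrices act on eigenvalues, and $\operatorname{abs}(A)=(A^2)^{1/2}$. For $\theta>0$, put

$$
\nu_\theta(A)=\sum_j(\sigma_j(A)-\theta)_+=\max_{h\ge0}\Big\{\sum_{j\le h}\sigma_j(A)-h\theta\Big\}.
$$

We use two classical facts (Bhatia, 1997). The sum of the $h$ largest singular values is a norm (Ky Fan). It is also at least the sum of the $h$ largest moduli of the eigenvalues $\mu_j(A)$ (Weyl). Hence, for all square matrices,

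$$
\nu_{\theta+\theta'}(A+B)\le\nu_\theta(A)+\nu_{\theta'}(B),\qquad
\sum_j(|\mu_j(A)|-\theta)_+\le\nu_\theta(A).\tag{1.1}
$$

The *coherence* of a family of nonzero vectors is the largest absolute cosine between two members with distinct indices.

## 2 The Probe Model

### 2.1 The model assumptions

A problem consists of $m$ continuously differentiable functions $g_1,\dots,g_m:\mathbb R^n\to\mathbb R$. A data structure with space $s$ and $t$ probes has a memory map $c:\mathbb R^n\to\mathbb R^s$. For each query $e$, a deterministic procedure reads at most $t$ coordinates of $c(x)$, adaptively, and returns $g_e(x)$. The procedure is otherwise unrestricted.

Some assumption on $c$ is necessary, since one real number can encode the whole input. We call the structure *regular* if $c$ is continuously differentiable on a dense open set. This covers linear memory, and so the group model with arbitrary integer coefficients. It also covers any preprocessing by a bounded number of arithmetic operations and comparisons.

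**Proposition 1.** *For a regular data structure, every nonempty open subset of $\mathbb R^n$ contains a point $x$ with the following property. There are $z_1,\dots,z_s\in\mathbb R^n$ such that each gradient $\nabla g_e(x)$ lies in the span of at most $t$ of them.*

We therefore study vectors of the form

$$
v_e=\sum_{i=1}^t w_i(e)\,z_{j_i(e)},\qquad e\in[m],\tag{2.1}
$$

with arbitrary addresses $j_i(e)\in[s]$ and coefficients $w_i(e)\in\mathbb R$. Throughout, $m\ge16$, $t\ge1$, $0<\varepsilon\le1$, and Sections 3 and 4 assume $s\le m^{1-\varepsilon}$.

Equation (2.1) describes a regression whose observations are the queries. Probe $i$ supplies the $s$ predictors

$$
e\longmapsto w_i(e)\,\mathbf 1\{j_i(e)=j\},\qquad j\in[s].\tag{2.2}
$$

Every coordinate of $v_e$, as a function of $e$, is a response that these predictors fit exactly.

### 2.2 The direct and indirect effects

Let $\mathcal F_1,\dots,\mathcal F_t$ be any subspaces of a Euclidean space. Later $\mathcal F_i$ will be spanned by weighted versions of (2.2). For $S\subseteq[t]$, let $\Pi_S$ be the orthogonal projection onto $\sum_{i\in S}\mathcal F_i$, with $\Pi_\emptyset=0$. Define

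$$
\Delta_S=\sum_{R\subseteq S}(-1)^{|S\setminus R|}\Pi_R,\qquad\text{so that}\qquad \Pi_S=\sum_{R\subseteq S}\Delta_R.\tag{2.3}
$$

We call $\Delta_{\{i\}}$ the direct effect of probe $i$, and $\Delta_S$ with $|S|\ge2$ an indirect effect. Every effect is symmetric and has norm at most $2^t$.

**Example 1.** Let $a,b$ be orthonormal, $\mathcal F_1=\operatorname{span}(a+\alpha b)$ and $\mathcal F_2=\operatorname{span}(b)$. The response $a$ is fitted exactly. Yet the two direct effects together explain only $a^\top(\Delta_{\{1\}}+\Delta_{\{2\}})a=1/(1+\alpha^2)$. As $\alpha\to\infty$, the indirect effect $\Delta_{\{1,2\}}$ accounts for the whole fit. Its rank stays at most two and its norm at most one.

The projection onto the predictors of probe $i$, after adjusting for the other probes in a set $V\ni i$, is $\Pi_V-\Pi_{V\setminus\{i\}}$. Adjusted predictors are orthogonal to the covariates:

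$$
\Pi_{V\setminus\{i\}}\big(\Pi_V-\Pi_{V\setminus\{i\}}\big)=0.\tag{2.4}
$$

This elementary relation gives the main inequality of the paper.

**Proposition 2.** *For $T\subseteq[t]$ with $|T|\ge2$ and every $\theta>0$,*

$$
\nu_{6^t\theta}(\Delta_T)\le 6^t\max_{R,S\subsetneq T,\ R\cup S=T}\nu_\theta(\Delta_R\Delta_S).
$$

No angle between the subspaces appears in this bound. An indirect effect can have many large eigenvalues only if two effects of lower order overlap in many directions. The next section limits such overlaps.

## 3 Selection and Thresholding Procedure

We use the parameters

$$
\delta=\frac{\varepsilon}{2^{t+1}},\qquad H=2\cdot4^t(\log_2m+3),\qquad r=\Big\lceil\frac{4\log\log m}{\delta}\Big\rceil .
$$

### 3.1 Selection of the queries

Let $B\subseteq[m]$ and $S\subseteq[t]$ be nonempty. Join $e,f\in B$ if $j_i(e)=j_i(f)$ for some $i\in S$. Let $b_S(B)$ be the size of the largest connected component of this graph. Choose a nonempty $\Omega\subseteq[m]$ that maximizes the penalized size

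$$
|\Omega|\prod_{S\ne\emptyset}b_S(\Omega)^{-\delta}.\tag{3.1}
$$

Write $N=|\Omega|$ and $b_S=b_S(\Omega)$. We call the components of $\Omega$ in the graph for $S$ the *$S$-blocks*. Given $\Omega^*\subseteq\Omega$, define matrices indexed by $\Omega^*$ through

$$
K_S(e,f)=b_S^{-1}\,\mathbf 1\{e\text{ and }f\text{ lie in the same }S\text{-block}\}.
$$

**Lemma 1.** *We have $b_S\ge m^{\varepsilon/2}$ for every nonempty $S$. Moreover, there is $\Omega^*\subseteq\Omega$ with $|\Omega^*|\ge N/2$ such that:*

*(a) for each $i$, at most $H^{1/\delta}N/b_{\{i\}}$ of the $\{i\}$-blocks meet $\Omega^*$;*

*(b) for all nonempty $R,S$, we have $\|(K_RK_S)^r\|_F^2\le H^{13/\delta}N/b_{R\cup S}$.*

Part (b) says that alternately averaging over $R$-blocks and $S$-blocks spreads mass almost as widely as averaging over $(R\cup S)$-blocks. We fix this $\Omega^*$ from now on.

### 3.2 Thresholding of the effects

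For weights $\rho\in[0,1]^{\Omega^*}$, let $\mathcal F_i\subseteq\mathbb R^{\Omega^*}$ be spanned by the vectors $e\mapsto\rho_ew_i(e)\mathbf 1\{j_i(e)=j\}$, $j\in[s]$. The effects now depend on $\rho$. Put

$$
\theta_k=32^{\,t(k-t-1)}\quad(k\in[t]),\qquad \Lambda=4^tH/\theta_1 .
$$

Let $\widehat\Delta_S$ be obtained from $\Delta_S$ by replacing each eigenvalue $\mu$ with $\operatorname{sign}(\mu)(|\mu|-\theta_{|S|})_+$. Then

$$
\|\Delta_S-\widehat\Delta_S\|\le\theta_{|S|},\qquad \|\widehat\Delta_S\|\le2^t,\qquad \operatorname{tr}\operatorname{abs}(\widehat\Delta_S)=\nu_{\theta_{|S|}}(\Delta_S).\tag{3.2}
$$

The *leverage of order $k$* of query $e$ is

$$
\kappa_k(e;\rho)=\sum_{|S|=k}b_S\operatorname{abs}(\widehat\Delta_S)(e,e).
$$

It is nonnegative, and it is zero when $\rho_e=0$.

**Lemma 2.** *Let $\rho\in[0,1]^{\Omega^*}$, $k\in[t]$ and $L\ge1$.*

*(a) If $\kappa_k(e;\rho)\le L$ for all $e$, then $|\widehat\Delta_S(e,f)|\le LK_S(e,f)$ for all $e,f$ and all $|S|=k$.*

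*(b) If $\kappa_j(e;\rho)\le L$ for all $e$ and all $j<k$, then*

$$
\sum_e\kappa_k(e;\rho)\le2^t(\Lambda L)^{4r}N .
$$

Thus uniform bounds at lower orders give an average bound at the next order. To continue, we must turn this average bound into a uniform one.

## 4 Reweighting and Its Fixed Point

Deleting the queries of high leverage does not suffice, because deletion changes every projection and can create new ones. Instead we choose all weights at once. We first observe that very light queries do not disturb the others. Call $E\subseteq\Omega^*$ *$\gamma$-separated* if $\rho_f\le\gamma\rho_e$ for all $e\in E$ and $f\in\Omega^*\setminus E$.

**Lemma 3.** *There is $\gamma\in(0,1)$, independent of the weights, such that for all positive $\rho$ and every $\gamma$-separated $E$,*

$$
|\kappa_k(e;\rho)-\kappa_k(e;\rho\mathbf 1_E)|\le1\qquad(e\in E,\ k\in[t]).
$$

The number $\gamma$ depends on the coefficients $w_i(e)$, but it will not enter any final bound. Define targets by

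$$
L_0=1,\qquad L_k=(\Lambda^2L_{k-1})^{4r}.
$$

Define floors, for $k=t,\dots,1$, by

$$
\pi_{t+1}=1,\qquad \eta_k=\gamma^{m+1}\pi_{k+1},\qquad \pi_k=\eta_k\pi_{k+1}.
$$

Give each query one factor $y_{e,k}\in[\eta_k,1]$ for each order, and put $\rho_e=\prod_ky_{e,k}$. Consider the simultaneous update

$$
y_{e,k}\longleftarrow\min\big\{1,\ \max\{\eta_k,\ y_{e,k}+L_k-\kappa_k(e;\rho)\}\big\}.\tag{4.1}
$$

We take a fixed point of (4.1) and set its lightest weights to zero. Lower orders have much lower floors, so a query that violates a bound of low order cannot affect the count of violations at a higher order.

**Theorem 1.** *There is $\rho\in[0,1]^{\Omega^*}$ such that $\rho_e=1$ for at least $N/4$ queries, and $\kappa_k(e;\rho)\le2L_t$ for all $e$ and $k$.*

## 5 Theory

Let $u_1,\dots,u_m\in\mathbb R^n$ be unit vectors, and let $z_1,\dots,z_s\in\mathbb R^n$ be arbitrary. We use three conditions.

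- **(C1)** The coherence of $u_1,\dots,u_m$ is at most $\tau$, where $0<\tau<1$.
- **(C2)** Each $u_e$ is within distance $1/2$ of the span of at most $t$ of the $z_j$.
- **(C3)** $s\le m^{1-\varepsilon}$.

Condition (C1) describes the problem, (C2) says that queries are fast, and (C3) says that space is saved. Nothing is assumed about the size of the coefficients.

**Theorem 2 (Sparse Representation of Incoherent Vectors).** *There is an absolute constant $C$ such that (C1)–(C3) imply*

$$
\min\{\varepsilon\log m,\ \log(1/\tau)\}\le\Big(\frac{C\,2^t\log\log m}{\varepsilon}\Big)^{t+1}.
$$

For fixed $t$ and $\varepsilon$, the right side is a power of $\log\log m$. The three conditions are therefore incompatible when $\tau$ is polynomially small in $m$ and $m$ is large. Combining this with Proposition 1 gives our main result. Put $\varepsilon_m=\exp(-\sqrt{\log\log m})$.

**Theorem 3 (Near-Maximal Space Lower Bound).** *Let $m$ exceed an absolute constant. Suppose that, throughout some nonempty open set, the gradients of $g_1,\dots,g_m$ are nonzero and have coherence at most $m^{-\varepsilon_m}$. Then every regular data structure with $t\le\frac12\sqrt{\log\log m}$ probes has*

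$$
s>m^{1-\varepsilon_m}.
$$

Since $m$ cells and one probe always suffice, the exponent is optimal.

## 6 Applications

### 6.1 Explicit subset sums

Fix $d\ge3$ and let $q$ be a large prime. Place $n=q^2$ real weights on $\mathbb F_q^2$. For each polynomial over $\mathbb F_q$ of degree less than $d$, ask for the total weight on its graph. This is the set system of Nisan and Wigderson (1994).

There are $m=n^{d/2}$ queries. Each graph has $q$ points and two graphs share at most $d-1$, so the coherence is at most $(d-1)/q$. Theorem 3 applies directly.

**Corollary 1.** *Every regular data structure for this problem with $t\le\frac12\sqrt{\log\log n}$ probes uses at least $n^{d/2-o(1)}$ cells.*

Hence, for every fixed polynomial space bound, an explicit $0/1$ problem with polynomially many queries needs a superconstant number of probes.

### 6.2 Halfspace range summation

Here the points are fixed and their weights form the input. Our hard instance uses random points and thin slabs, as in Chazelle (1989).

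**Corollary 2.** *Fix $d\ge2$ and $\zeta>0$. For all large $n$ there are $n$ points in $\mathbb R^d$ such that every regular data structure for their halfspace sums with $t\le\frac15\sqrt{\log\log n}$ probes uses at least $n^{d-\zeta}$ cells.*

Halfspaces cut out $O(n^d)$ subsets of the points. So the space exponent for constant query time is exactly $d$, with or without subtraction.

### 6.3 Inner products

The input is $a_1,\dots,a_p,a'_1,\dots,a'_p\in\mathbb R^d$, and query $(i,j)$ asks for $\langle a_i,a'_j\rangle$. This is a real-valued analogue of the set intersection problem, for which nearly quadratic space is conjectured to be necessary at constant query time (Pătraşcu and Roditty, 2010).

**Corollary 3.** *Fix $\xi>0$ and let $d=\lceil p^\xi\rceil$. Every regular data structure for this problem with $t\le\frac12\sqrt{\log\log p}$ probes uses at least $p^{2-o(1)}$ cells.*

## 7 Discussion

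We have shown that a real data structure with few probes needs almost as much space as a table of all answers, whenever the queries are nearly orthogonal. Covariate adjustment is what frees the argument from any restriction on coefficients.

Two limitations remain. The proof uses Euclidean geometry, so it does not cover finite fields or the Boolean cell-probe model. It also handles all $2^t$ subsets of probes over $t$ rounds, which limits it to $t=O(\sqrt{\log\log m})$. In particular, it gives neither the full time–space tradeoff for range searching nor the polylogarithmic query bounds that would yield new rigid matrices (Dvir et al., 2019).

## Supplementary Materials

### A. Proof of Proposition 1

Shrink the open set so that $c$ is continuously differentiable on it. For $J\subseteq[s]$, let $c_J$ denote the corresponding coordinates. The points where the Jacobian $Dc_J$ attains its maximal rank form a nonempty open set. Shrinking once for each $J$, we make all these ranks constant. Take $x$ in the remaining set and put $z_j=\nabla c_j(x)$.

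Suppose query $e$ reads the cells $J$ on input $x$. Every $x'$ with $c_J(x')=c_J(x)$ produces the same probes and the same answer. So $g_e$ is constant on this level set. By the constant rank theorem, the level set is, near $x$, a $C^1$ manifold with tangent space $\ker Dc_J(x)$ at $x$. Hence $\nabla g_e(x)$ is orthogonal to this kernel, and so lies in $\operatorname{span}\{z_j:j\in J\}$. ∎

### B. Proof of Proposition 2

Fix $i\in T$. For $V\subseteq T$ containing $i$, set

$$
G_V=\sum_{R\cup S=V,\ i\notin R}\Delta_R\Delta_S .
$$

Expanding (2.4) by (2.3) gives

$$
0=\sum_{R\subseteq V\setminus\{i\}}\ \sum_{S\subseteq V,\ i\in S}\Delta_R\Delta_S=\sum_{V'\subseteq V,\ i\in V'}G_{V'} .
$$

By induction on $|V|$, every $G_V$ vanishes. The terms of $G_T$ with $S=T$ add up to $\Pi_{T\setminus\{i\}}\Delta_T$. Therefore

$$
\Pi_{T\setminus\{i\}}\Delta_T=-\sum_{R\cup S=T,\ i\notin R,\ S\ne T}\Delta_R\Delta_S .\tag{B.1}
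$$

Let $\mathcal W=\sum_{i\in T}\mathcal F_i$ and define $J\varphi=(\Pi_{T\setminus\{i\}}\varphi)_{i\in T}$ for $\varphi\in\mathcal W$. Since $|T|\ge2$, a vector in the kernel of $J$ is orthogonal to every $\mathcal F_i$ with $i\in T$. So $J$ is injective.

For each $S\subsetneq T$ choose $i(S)\in T\setminus S$. Then $\Delta_S=\Delta_S\Pi_{T\setminus\{i(S)\}}$. Form a block matrix $M$, indexed by $T\times T$, by adding $-\Delta_R\Delta_S$ to block $(i,i(S))$ for each triple $(i,R,S)$ in (B.1). Then (B.1) reads

$$
J\Delta_T=MJ\quad\text{on }\mathcal W .
$$

The matrix $\Delta_T$ preserves $\mathcal W$ and vanishes on $\mathcal W^\perp$. Its restriction to $\mathcal W$ is similar to the restriction of $M$ to the invariant subspace $J\mathcal W$. So its nonzero eigenvalues occur among those of $M$, with multiplicity. Since $\Delta_T$ is symmetric, the second inequality in (1.1) gives $\nu_{6^t\theta}(\Delta_T)\le\nu_{6^t\theta}(M)$.

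Finally, $M$ is a sum of at most $t3^t\le6^t$ matrices, each having a single block $-\Delta_R\Delta_S$ with $R,S\subsetneq T$ and $R\cup S=T$. The first inequality in (1.1) completes the proof. ∎

### C. Proof of Lemma 1

Comparing $\Omega$ with $[m]$ in (3.1) gives $N\ge m^{1-2^t\delta}=m^{1-\varepsilon/2}$. There are at most $s$ blocks for $\{i\}$. Hence $b_S\ge b_{\{i\}}\ge N/s\ge m^{\varepsilon/2}$ for $i\in S$.

Passing to a subset cannot enlarge a component. Maximality therefore gives, for all nonempty $\Omega'\subseteq\Omega$ and $T\subseteq[t]$,

$$
|\Omega'|\le N\big(b_T(\Omega')/b_T\big)^\delta .\tag{C.1}
$$

*Step 1: small blocks.* For each $i$, mark all queries in $\{i\}$-blocks of size at most $H^{-1/\delta}b_{\{i\}}$. By (C.1) this marks at most $N/H$ queries. The other $\{i\}$-blocks number at most $H^{1/\delta}N/b_{\{i\}}$.

*Step 2: dense sets.* Fix nonempty $R,S$ and put $T=R\cup S$. For $B\subseteq\Omega$, let

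$$
\operatorname{vol}(B)=b_R\,\#\{R\text{-blocks meeting }B\}+b_S\,\#\{S\text{-blocks meeting }B\}.
$$

Note that $\operatorname{vol}(B)\ge2|B|$. Let $a\in\{1,2,4,\dots\}$ with $a<2m$. Call a nonempty $B$ *dense* if

$$
H(a/b_T)^\delta\operatorname{vol}(B)<|B|\le a .
$$

Take a maximal family of dense sets such that no $R$-block or $S$-block meets two members. In their union $\Omega'$, two queries joined through a probe in $T$ lie in the same member. So $b_T(\Omega')\le a$ if the family is nonempty. By (C.1), the volumes of the members sum to at most $N/H$.

Mark every $R$-block and $S$-block that meets a member. This marks at most $N/H$ queries. By maximality, every dense set contains a marked query.

Do this for all $(R,S,a)$, and let $\Omega^*$ be the set of unmarked queries. The two steps mark at most $4^t(\log_2m+3)N/H=N/2$ queries, and (a) holds. For nonempty $B\subseteq\Omega^*$, choose $a$ with $|B|\le a<2|B|\le\operatorname{vol}(B)$. Since $B$ is not dense,

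$$
|B|\le H\operatorname{vol}(B)\big(\operatorname{vol}(B)/b_T\big)^\delta .\tag{C.2}
$$

*Step 3: one round of averaging.* Each $K_S$ is symmetric and nonnegative with row sums at most one, so it contracts both $\ell_1$ and $\ell_2$. Let $\varphi\ge0$ be a vector on $\Omega^*$ with $\|\varphi\|_1\le1$. Put

$$
\varphi'=K_RK_S\varphi,\qquad Z=\max\{1,b_T\|\varphi\|_2^2\},\qquad Z'=\max\{1,b_T\|\varphi'\|_2^2\}.
$$

We claim that

$$
Z'\le H^3Z^{1-\delta/4}.\tag{C.3}
$$

Let $F=K_R\varphi'$ and $G=K_S\varphi$. Both are nonnegative with $\ell_1$ norm at most one, and

$$
\|\varphi'\|_2^2=\langle F,G\rangle=\int_0^1\!\!\int_0^1|B_{x,y}|\,dx\,dy,\qquad B_{x,y}=\{e\in\Omega^*:F(e)>x,\ G(e)>y\}.
$$

On an $R$-block, $F$ equals the mass of $\varphi'$ in that block divided by $b_R$. Let $\alpha(x)$ be $b_R$ times the number of $R$-blocks where this value exceeds $x$. Define $\beta(y)$ in the same way from $G$ and $S$. The Markov and Cauchy–Schwarz inequalities give

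$$
\alpha(x),\ \beta(x)\le\min\{1/x,\ Z/(b_Tx^2)\}.
$$

Set $x_0=\sqrt Z/b_T$, which lies in $[1/m,1]$ because $1\le Z\le b_T\le m$. The region $\min(x,y)\le x_0$ contributes at most $2x_0$ to the integral.

Elsewhere $\operatorname{vol}(B_{x,y})\le\alpha(x)+\beta(y)\le2/x_0$, so (C.2) gives

$$
|B_{x,y}|\le4HZ^{-\delta/2}\max\{\alpha(x),\beta(y)\}.
$$

Also $|B_{x,y}|\le\min\{\alpha(x),\beta(y)\}$. The geometric mean of these two bounds yields

$$
|B_{x,y}|\le\frac{2\sqrt H\,Z^{1-\delta/4}}{b_T\,xy}.
$$

Integrating,

$$
b_T\|\varphi'\|_2^2\le2\sqrt Z+2\sqrt H(\log m)^2Z^{1-\delta/4}\le H^3Z^{1-\delta/4},
$$

since $H\ge\max\{9,\log m\}$. This proves (C.3).

*Step 4: iteration.* Start from a coordinate vector, for which $Z\le m$. After $r$ rounds,

$$
\log Z\le\frac{12\log H}{\delta}+(1-\delta/4)^r\log m\le\frac{12\log H}{\delta}+1\le\frac{13\log H}{\delta}.
$$

So every column of $(K_RK_S)^r$ has squared norm at most $H^{13/\delta}/b_T$. Summing over at most $N$ columns proves (b). ∎

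### D. Proof of Lemma 2

For $i\in S$, each spanning vector of $\mathcal F_i$ is supported in one $S$-block. Hence all $\Pi_R$ with $R\subseteq S$ are block diagonal with respect to the $S$-blocks, and so are $\Delta_S$ and $\widehat\Delta_S$.

For symmetric $A$, Cauchy–Schwarz in an eigenbasis gives

$$
A(e,f)^2\le\operatorname{abs}(A)(e,e)\,\operatorname{abs}(A)(f,f).
$$

This proves (a). Since $\widehat\Delta_S^{\,2}\preceq2^t\operatorname{abs}(\widehat\Delta_S)$, the hypothesis of (a) also gives

$$
|(\widehat\Delta_S^{\,2})(e,f)|\le2^tLK_S(e,f).\tag{D.1}
$$

For (b), by (3.2) it suffices to prove $b_T\,\nu_{\theta_k}(\Delta_T)\le(\Lambda L)^{4r}N$ whenever $|T|=k$. Note that $4r\ge16/\delta$.

If $T=\{i\}$, then $\Delta_T$ is a projection whose rank is at most the number of $\{i\}$-blocks meeting $\Omega^*$. Lemma 1(a) gives the bound.

Now let $k\ge2$, and let $R,S\subsetneq T$ have union $T$. Expand the trace as a sum of products of entries, and apply (D.1), then $\operatorname{tr}(A^2)\le\|A\|_F^2$, then Lemma 1(b):

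$$
\begin{aligned}
\sum_j\sigma_j(\widehat\Delta_R\widehat\Delta_S)^{4r}
&=\operatorname{tr}\big[(\widehat\Delta_R^{\,2}\widehat\Delta_S^{\,2})^{2r}\big]\\
&\le(2^tL)^{4r}\operatorname{tr}\big[(K_RK_S)^{2r}\big]
\le(2^tL)^{4r}H^{13/\delta}N/b_T .
\end{aligned}
$$

For $\theta_1\le\theta\le1$ we have $(\sigma-\theta)_+\le(\sigma/\theta_1)^{4r}$. By (3.2),

$$
\|\Delta_R\Delta_S-\widehat\Delta_R\widehat\Delta_S\|\le2^{t+1}\theta_{k-1}.
$$

Since $2^{t+1}+1\le5^t$, (1.1) now gives

$$
\nu_{5^t\theta_{k-1}}(\Delta_R\Delta_S)\le\nu_{\theta_{k-1}}(\widehat\Delta_R\widehat\Delta_S)\le(2^tL/\theta_1)^{4r}H^{13/\delta}N/b_T .
$$

Finally, $\theta_k=32^t\theta_{k-1}\ge6^t5^t\theta_{k-1}$. Proposition 2 yields

$$
b_T\,\nu_{\theta_k}(\Delta_T)\le6^t(2^tL/\theta_1)^{4r}H^{13/\delta}N\le(\Lambda L)^{4r}N.\qquad∎
$$

### E. Proofs of Lemma 3 and Theorem 1

**Proof of Lemma 3.** Fix $S$ and $E$, and split the coordinates into $E$ and $E^c=\Omega^*\setminus E$. Let $\mathcal W$ be the space $\sum_{i\in S}\mathcal F_i$ for unit weights. Let $\mathcal V$ be its restriction to $E$, and let $\mathcal N=\{v':(0,v')\in\mathcal W\}$. Choose a linear map $G_0:\mathbb R^E\to\mathbb R^{E^c}$ with $(v,G_0v)\in\mathcal W$ for all $v\in\mathcal V$. None of these objects depends on $\rho$.

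With $D=\operatorname{diag}(\rho)$, the weighted space is

$$
D\mathcal W=(I+G)\,(D_E\mathcal V\oplus D_{E^c}\mathcal N),\qquad G(v,v')=(0,\ D_{E^c}G_0D_E^{-1}v).
$$

If $E$ is $\gamma$-separated, then $\|G\|\le\gamma\|G_0\|$. The space $D\mathcal W$ and the direct sum have equal dimension, and each unit vector of the direct sum is within $\|G\|$ of $D\mathcal W$. So their orthogonal projections differ by at most $\gamma\|G_0\|$. The projection onto the direct sum is block diagonal, and its $E$-block is that of $\Pi_S$ for the weights $\rho\mathbf 1_E$.

There are finitely many pairs $(S,E)$. Hence, uniformly in $\rho$, each $\Delta_S$ is within $O(\gamma)$ of a block diagonal matrix whose $E$-block is the effect for $\rho\mathbf 1_E$. The map $A\mapsto(\operatorname{abs}(A)-\theta I)_+$ acts blockwise and is uniformly continuous on symmetric matrices of norm at most $2^t$. Any sufficiently small $\gamma$ therefore works. ∎

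**Proof of Theorem 1.** Positive weights do not change the dimension of any of the spaces, so the projections and leverages are continuous in $y$. Thus (4.1) maps a compact box continuously into itself, and Brouwer's theorem gives a fixed point. At this point,

$$
y_{e,k}<1\ \Rightarrow\ \kappa_k(e;\rho)\ge L_k,\qquad\quad
y_{e,k}>\eta_k\ \Rightarrow\ \kappa_k(e;\rho)\le L_k .\tag{E.1}
$$

Fix $k\in\{1,\dots,t+1\}$. There are at most $m$ weights, so one of the disjoint intervals $(\gamma^{h+1}\pi_k,\gamma^h\pi_k)$, $0\le h\le m$, contains none. For this $h$, the set

$$
E_k=\{e:\rho_e\ge\gamma^h\pi_k\}
$$

is $\gamma$-separated. It has two further properties.

First, if $y_{e,j}=1$ for all $j<k$, then $\rho_e\ge\prod_{j\ge k}\eta_j=\pi_k$, so $e\in E_k$.

Second, if $e\in E_k$ and $j<k$, then $y_{e,j}\ge\rho_e\ge\gamma^m\pi_k>\eta_{k-1}\ge\eta_j$. By (E.1) and Lemma 3,

$$
\kappa_j(e;\rho\mathbf 1_{E_k})\le L_j+1\le2L_{k-1}\qquad(j<k).\tag{E.2}
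$$

This also holds outside $E_k$, where the leverage is zero.

For $k\le t$, Lemma 2(b) therefore gives

$$
\sum_e\kappa_k(e;\rho\mathbf 1_{E_k})\le2^t(2\Lambda L_{k-1})^{4r}N .
$$

Consider a query whose first factor below one is $y_{e,k}$. It lies in $E_k$ by the first property. By (E.1) and Lemma 3, it contributes at least $L_k-1\ge L_k/2$ to this sum. The number of such queries is at most

$$
2^{t+1}(2/\Lambda)^{4r}N\le N/(4t).
$$

Summing over $k$, at least $N/2-N/4$ queries have weight one, and they all lie in $E_{t+1}$. By (E.2) with $k=t+1$, the weights $\rho\mathbf 1_{E_{t+1}}$ have both required properties. ∎

### F. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** By (C2), choose $v_e$ as in (2.1) with $\|u_e-v_e\|_2\le1/2$, padding with zero coefficients if needed. Take the weights of Theorem 1. Let $U$ and $V$ have rows $\rho_eu_e^\top$ and $\rho_ev_e^\top$ for $e\in\Omega^*$. Then

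$$
\|U\|_F^2\ge N/4,\qquad\|U-V\|_F^2\le\|U\|_F^2/4,\qquad\Pi_{[t]}V=V .
$$

It follows that $\operatorname{tr}(U^\top\Pi_{[t]}U)\ge\frac34\|U\|_F^2$. By (2.3) and (3.2),

$$
\Big\|\Pi_{[t]}-\sum_{S\ne\emptyset}\widehat\Delta_S\Big\|\le2^t\theta_t\le\frac1{16}.
$$

Therefore

$$
\sum_{S\ne\emptyset}\operatorname{tr}(U^\top\widehat\Delta_SU)\ge\tfrac12\|U\|_F^2\ge N/8 .
$$

On the other hand, Lemma 2(a), (C1) and Lemma 1 give

$$
\operatorname{tr}(U^\top\widehat\Delta_SU)\le2L_t\sum_{e,f}K_S(e,f)\,|\langle u_e,u_f\rangle|\le2L_tN(b_S^{-1}+\tau)\le2L_tN(m^{-\varepsilon/2}+\tau).
$$

Comparing the last two displays,

$$
\min\{m^{\varepsilon/2},1/\tau\}\le2^{t+5}L_t\le\Lambda^2L_t .
$$

The definition of $L_k$ gives $\log(\Lambda^2L_k)\le5r\log(\Lambda^2L_{k-1})$. Hence

$$
\min\{\varepsilon\log m,\ \log(1/\tau)\}\le4(5r)^t\log\Lambda .
$$

Finally, $5r\le50\cdot2^t\varepsilon^{-1}\log\log m$ and $\log\Lambda=O(t^2+\log\log m)=O(2^t\log\log m)$. ∎

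**Proof of Theorem 3.** Suppose $s\le m^{1-\varepsilon_m}$. By Proposition 1, the normalized gradients at some point satisfy (C1)–(C3) with $\varepsilon=\varepsilon_m$ and $\tau=m^{-\varepsilon_m}$. Put $\lambda=\log\log m$. Taking logarithms in Theorem 2 and using $t\le\frac12\sqrt\lambda$,

$$
\lambda-\sqrt\lambda\le(t+1)\big\{\log(C\lambda)+t\log2+\sqrt\lambda\big\}\le\Big(\frac12+\frac{\log2}{4}+o(1)\Big)\lambda .
$$

This is false for large $m$. ∎

### G. Proofs of Corollaries 2 and 3

**Proof of Corollary 2.** Let $\xi=\min\{1/4,\zeta/(3d)\}$, $\omega=n^{\xi-1}$ and $h=n^{2\xi-1}$. For $a=(a_0,\dots,a_{d-1})\in(h\mathbb Z)^d\cap[0,1/(4d)]^d$, define the slab

$$
\mathcal S_a=\Big\{x\in[0,1]^d:\ 0\le x_d-a_0-\sum_{i=1}^{d-1}a_ix_i<\omega\Big\}.
$$

There are $m=\Theta(n^{d(1-2\xi)})$ slabs, each of volume $\omega$ when $n$ is large. Two distinct slabs with equal slopes are disjoint. If a slope differs, integrating over that coordinate shows that their intersection has volume at most $2\omega^2/h=2/n$.

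Draw $n$ independent uniform points from the cube. By the Chernoff bound, a given slab has fewer than $n^\xi/2$ points with probability at most $\exp(-n^\xi/8)$. A given intersection has at least $j$ points with probability at most $2^j/j!$. Take $j=\lceil n^{\xi/4}\rceil$ and apply a union bound. For some point set, the incidence vectors of the slabs then have coherence at most $2n^{-3\xi/4}\le m^{-\varepsilon_m}$.

Each slab sum is a difference of two halfspace sums. It can therefore be computed with $2t\le\frac12\sqrt{\log\log m}$ probes. Theorem 3 gives $s>m^{1-\varepsilon_m}\ge n^{d-\zeta}$ for large $n$. ∎

**Proof of Corollary 3.** Draw the $2p$ vectors independently and uniformly from $\{\pm d^{-1/2}\}^d$. By the Chernoff bound and a union bound, for large $p$ some outcome has all pairwise inner products at most $d^{-1/3}$ in absolute value.

The gradient of $\langle a_i,a'_j\rangle$ has $a'_j$ in the position of $a_i$, has $a_i$ in the position of $a'_j$, and is zero elsewhere. At this outcome, the $m=p^2$ gradients have norm $\sqrt2$ and coherence at most $d^{-1/3}/2$. In a neighbourhood, their coherence is at most $d^{-1/3}\le m^{-\varepsilon_m}$. Theorem 3 applies. ∎
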